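\documentclass[a4paper,oneside,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}

\title{A plank theorem for spaces of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the \emph{relative width} of an arbitrary subset of a metric space. For a zone on the unit sphere it is the usual width divided by $\pi$. We prove that if finitely many sets cover a compact Riemannian manifold, or Alexandrov space, of nonnegative curvature, then their relative widths add up to at least $1$. On a closed $d$-dimensional manifold, sets of total relative width $w<1$ miss at least the fraction $(1-w)^d$ of the volume, and this fraction is optimal.

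Fejes T\'oth's zone conjecture and its extension to spherical segments are special cases, and a local form of the theorem contains the theorem of Kadets. New consequences include a sharp plank theorem for the rotation group and a version of the zone theorem for non-symmetric convex sets. We also show that zones of a given total width leave uncovered as much of the $d$-sphere as a single zone does, up to a factor $e^{O(\sqrt d)}$.
\end{abstract}

\maketitle

\section{Introduction}

Bang~\cite{Bang} proved that planks covering a ball in $\R^d$ have total width at least its diameter. Kadets~\cite{Kadets} replaced planks by arbitrary convex sets: their inradii must add up to at least the radius of the ball. The first curved analog was proposed by Fejes T\'oth~\cite{FT}. Let $S\subset\R^{d+1}$ be the unit sphere. A \emph{spherical segment} of width $b-a$ consists of the points of $S$ whose distance from a fixed point lies in $[a,b]\subset[0,\pi]$. It is a \emph{zone} if $a+b=\pi$.

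\begin{theorem}[Jiang, Polyanskii~\cite{JP} for zones; Glazyrin, Karasev, Polyanskii~\cite{GKP}]
\label{theorem:zones}
Spherical segments covering $S$ have total width at least $\pi$.
\end{theorem}

The published proofs use the linear space around the sphere. They take either signed sums of normal vectors~\cite{JP} or products of linear functions~\cite{OM,Zhao,GKP}. We show that the sign of the curvature is enough, and that the covering sets may be arbitrary.

By a \emph{space of nonnegative curvature} we mean a complete, locally compact geodesic space of curvature $\geq0$ in the sense of Alexandrov; see~\cite{BBI}. Examples are complete connected Riemannian manifolds of nonnegative sectional curvature, convex bodies in $\R^d$ or in $S$, and convex hypersurfaces in $\R^d$. We write $|xy|$ or $\dist(x,y)$ for the distance.

Let $E$ be a subset of a metric space $M$. Its \emph{relative width} $w(E)$ is the infimum of all $p\in(0,1)$ such that
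\begin{equation}
\label{equation:width}
\text{for every } y\in M \text{ there is } v\in M \text{ with } (1-p)\,|yv|<\dist(v,E).
\end{equation}
If there is no such $p$, we put $w(E)=1$. Thus every point must lie in a ball that misses $E$ after being shrunk by the factor $1-p$. This is a variant of the classical notion of porosity. It does not change when $E$ is replaced by its closure $\overline E$.

\begin{theorem}
\label{theorem:main}
Let $E_1,\dots,E_n$ be subsets of a compact space $M$ of nonnegative curvature, and let $w=w(E_1)+\dots+w(E_n)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $E_1,\dots,E_n$ cover $M$, then $w\geq1$.
\item If $M$ is a closed $d$-dimensional Riemannian manifold and $w<1$, then
\[
\vol\Big(M\setminus\bigcup_{i=1}^n\overline{E_i}\Big)\geq(1-w)^d\vol M.
\]
\end{enumerate}
\end{theorem}

The factor $(1-w)^d$ is optimal on every such manifold, and part (i) is false for general geodesic spaces; see Section~\ref{section:discussion}.

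The definition of a plank extends to $M$ as follows. A $1$-Lipschitz function $u\colon M\to[0,L]$, where $L>0$, is a \emph{height function} if every $y\in M$ is at distance $u(y)$ from some point of $u^{-1}(0)$ and at distance $L-u(y)$ from some point of $u^{-1}(L)$. A \emph{plank} is a set $u^{-1}([a,b])$ with $0\leq a\leq b\leq L$.

\begin{corollary}
\label{corollary:planks}
Let $u_i\colon M\to[0,L_i]$ be height functions on a compact space of nonnegative curvature. If the planks $u_i^{-1}([a_i,b_i])$, $i=1,\dots,n$, cover $M$, then
\[
\sum_{i=1}^n\frac{b_i-a_i}{L_i}\geq1.
\]
\end{corollary}

Adjacent planks of one height function give equality. The distance from a point of $S$ is a height function with $L=\pi$, which gives Theorem~\ref{theorem:zones}. Here are three other examples.

\begin{itemize}[leftmargin=2em]
\item The distance from a proper projective subspace of a real, complex or quaternionic projective space of diameter $\pi/2$ is a height function with $L=\pi/2$.
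\item For unit vectors $a,b\in\R^m$, $m\geq2$, the angle between $ga$ and $b$ is a height function of $g\in SO(m)$ with $L=\pi$. Here we use the bi-invariant metric in which a planar rotation by the angle $t\in[0,\pi]$ is at distance $t$ from the identity. It follows that for any unit vectors $a_i,b_i$ and positive $\alpha_i$ with $\sum\alpha_i=\pi/2$, some rotation $g$ satisfies $|\langle ga_i,b_i\rangle|\geq\sin\alpha_i$ for all $i$.
\item A Cartan--M\"unzner polynomial of degree $k$ equals $\cos ku$ on $S$, where $u$ is a height function with $L=\pi/k$; see~\cite{Munzner}. So if the $\delta_i$-neighborhoods of level sets of such polynomials, of degrees $k_i$, cover $S$, then $\sum k_i\delta_i\geq\pi/2$. For these polynomials this is the bound conjectured in~\cite{GKP}; see also~\cite{GKP2}.
\end{itemize}

The next consequence extends the zone theorem in the way that the theorem of Kadets extends that of Bang. A zone of width $2\alpha$ is cut from $S$ by a Euclidean plank circumscribed about the ball of radius $\sin\alpha$ centered at the origin. We replace this plank by any convex set with the same inscribed ball.

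\begin{corollary}
\label{corollary:kadets}
Let $C_1,\dots,C_n\subset\R^{d+1}$ be closed convex sets. Suppose that the ball of radius $\sin\alpha_i$ centered at the origin, where $0<\alpha_i<\pi/2$, is a largest ball in $C_i$. If these sets cover two antipodal caps of $S$ of spherical radius $\alpha\leq\pi/2$, then $\alpha_1+\dots+\alpha_n\geq\alpha$. In particular, if they cover $S$, then $\alpha_1+\dots+\alpha_n\geq\pi/2$.
\end{corollary}

Next we turn to partial coverings. Answering a question of Bezdek~\cite{Bezdek}, Bakaev and Polyanskii~\cite{BP} proved that planks of a given total width cover no more of a Euclidean ball than one central plank of that width. On the sphere, the cap covering theorem of Polyanskii~\cite{Pol} says, in its dual form, that zones of total width $2\alpha<\pi$ fit in one zone of width $2\alpha$, provided that they leave only one pair of antipodal components uncovered. Without that hypothesis the inclusion fails, but the volume bound that it implies survives up to a subexponential factor. Let $\sigma$ be the uniform probability measure on $S$.

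\begin{theorem}
\label{theorem:partial}
If zones $Z_1,\dots,Z_n\subset S$ have total width $2\alpha<\pi$, then
\[
\sigma\Big(S\setminus\bigcup_{i=1}^nZ_i\Big)\geq\frac2\pi\exp\Big(-\frac{1+\alpha\sqrt d}{1-2\alpha/\pi}\Big)\cos^d\alpha .
\]
\end{theorem}

One zone of width $2\alpha$ leaves a set of measure at most $\cos^d\alpha$, so the exponential rate is exact for every $\alpha$. For comparison, adding up the measures of the zones is useful only for $\alpha=O(1/\sqrt d)$, and bounds in terms of Euclidean widths can become void when $\alpha>1$.

Finally, there is a local statement that needs no compactness. Define $w_R(E)$ in the same way as $w(E)$, adding the requirement $|yv|<R$ to~\eqref{equation:width}.

\begin{theorem}
\label{theorem:local}
If sets $E_1,\dots,E_n$ cover a closed ball of radius $r>0$ in a space of nonnegative curvature, then $w_R(E_1)+\dots+w_R(E_n)\geq r/(r+R)$ for every $R>0$.
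\end{theorem}

A convex set $E_i\subset\R^d$ of inradius $r_i$ has $w_R(E_i)\leq r_i/R$: from a point $y\in E_i$, go along the outer normal of the nearest supporting hyperplane. Letting $R\to\infty$, we recover the theorem of Kadets.

As in Bang's proof, an uncovered point is found by solving an extremal problem. Bang maximizes a quadratic function of a signed sum of vectors. Balitskiy~\cite{Balitskiy} and Ambrus~\cite{Ambrus} let each summand range over a larger set. We cannot add points of $M$, so we minimize a weighted sum of squared distances instead, as in the definition of the Fr\'echet mean. It is known in statistics that such a mean is repelled by the cut loci of the data~\cite{HH,LB}, and our argument uses a quantitative effect of the same kind. To estimate volumes we add one more squared distance and let its center move. This device comes from Cabr\'e's Alexandrov--Bakelman--Pucci estimate on manifolds~\cite{Cabre}; see also~\cite{CMS}. It plays the role of the Bang map in~\cite{BP}.

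\section{Shrinking balls instead of removing planks}
\label{section:proof}

Theorems~\ref{theorem:main} and~\ref{theorem:local} follow from one statement about families of balls. An open ball $B(v,\rho)$ always comes with a specified center $v$ and radius $\rho>0$.

\begin{theorem}
\label{theorem:balls}
Let $M$ be a space of nonnegative curvature, and let $p_0,p_1,\dots,p_n$ be positive numbers with sum less than $1$. For $i=1,\dots,n$, let $\mathcal B_i$ be a finite non-empty family of open balls of radii at most $R$. Denote by $U_i$ their union, and by $U_i'$ the union of the concentric closed balls with radii multiplied by $1-p_i$. Then one can assign to each $o\in M$ a point $x(o)\in M$ so that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $x(o)\notin U_i\setminus U_i'$ for $i=1,\dots,n$;
\item $p_0\dist(o,x(o))\leq(p_1+\dots+p_n)R$;
\item if $M$ is a Riemannian manifold without boundary, then $\dist(x(o),x(o'))\geq p_0|oo'|$ for all $o,o'\in M$.
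\end{enumerate}
\end{theorem}

\begin{proof}[Theorem~\ref{theorem:balls} implies Theorems~\ref{theorem:main} and~\ref{theorem:local}]
In the setting of Theorem~\ref{theorem:main}, suppose that $w<1$. Take any $p_0\in(0,1-w)$, and choose $p_i>w(E_i)$ so that $p_0+\dots+p_n<1$. By~\eqref{equation:width}, every point of $M$ lies in a ball $B(v,\rho)$ with $(1-p_i)\rho<\dist(v,E_i)$. Let $\mathcal B_i$ be a finite covering of $M$ by such balls. Then $U_i=M$, and $U_i'$ is disjoint from $\overline{E_i}$. By (a), every point $x(o)$ lies outside $\bigcup\overline{E_i}$. This proves (i).

By (c), the map $o\mapsto x(o)$ is injective, and its inverse is a $(1/p_0)$-Lipschitz map from a subset of $M\setminus\bigcup\overline{E_i}$ onto $M$. Such a map multiplies $d$-dimensional Hausdorff measure by at most $p_0^{-d}$. Letting $p_0\to1-w$, we obtain (ii).

If the inequality of Theorem~\ref{theorem:local} fails, choose $p_i>w_R(E_i)$ with sum $P<r/(r+R)$, and put $p_0=PR/r$. Then $p_0+P<1$. Construct $\mathcal B_i$ as above, now as a finite covering of the given ball by balls of radii at most $R$. Let $o$ be the center of the given ball. By (b), the point $x(o)$ lies in this ball, and hence in every $U_i$. By (a), it lies in no $E_i$, a contradiction.
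\end{proof}

The proof of Theorem~\ref{theorem:balls} uses two standard facts about a space of nonnegative curvature. The first is Toponogov's theorem~\cite{BBI}: if shortest paths from $x$ to $y$ and from $x$ to $v$ form the angle $\varphi$, then
\begin{equation}
\label{equation:hinge}
|yv|^2\leq|xy|^2+|xv|^2-2|xy|\,|xv|\cos\varphi.
\end{equation}
On a complete manifold without boundary, only one of the two geodesics has to be shortest~\cite[Chapter~2]{CE}. That is, if $\eta\in T_xM$ is the initial velocity of a shortest path $[0,1]\to M$ from $x$ to $v$, then
\begin{equation}
\label{equation:exp}
\dist(\exp_x\xi,v)\leq|\xi-\eta|\quad\text{for all }\xi\in T_xM.
\end{equation}
We say that such a vector $\eta$ \emph{leads to} $v$.

The second fact is the inequality of Lang and Schroeder~\cite{LS}: if finitely many shortest paths start at one point and form the angles $\varphi_{jk}$, then
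\begin{equation}
\label{equation:gram}
\sum_{j,k}c_jc_k\cos\varphi_{jk}\geq0\quad\text{whenever all } c_j\geq0.
\end{equation}
On a manifold this is clear, since the left-hand side is the squared length of a tangent vector.

\begin{proof}[Proof of Theorem~\ref{theorem:balls}]
For $0<p<1$ and $\rho>0$, consider the $C^1$ function
\[
\psi_{p,\rho}(t)=
\begin{cases}
pt^2-p(1-p)\rho^2, & 0\leq t\leq(1-p)\rho,\\
-(1-p)(\rho-t)^2, & (1-p)\rho\leq t\leq\rho,\\
0, & t\geq\rho.
\end{cases}
\]
It is negative exactly when $t<\rho$. We have $\psi_{p,\rho}'(t)=2t\,a_{p,\rho}(t)$, where $a_{p,\rho}(t)$ equals $p$, $(1-p)(\rho/t-1)$ and $0$ on the three intervals. The function $a_{p,\rho}$ is non-increasing with values in $[0,p]$. So $\psi_{p,\rho}$ is a concave function of $t^2$, and
\begin{equation}
\label{equation:concave}
\psi_{p,\rho}(t')-\psi_{p,\rho}(t)\leq a_{p,\rho}(t)\,(t'^2-t^2)\quad\text{for all }t,t'\geq0.
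\end{equation}
Put
\[
f_i(y)=\min_{B(v,\rho)\in\mathcal B_i}\psi_{p_i,\rho}(|yv|),
\qquad
F_o(y)=p_0|yo|^2+\sum_{i=1}^nf_i(y).
\]
The functions $f_i$ are bounded and continuous, and closed balls in $M$ are compact. Hence $F_o$ attains its minimum. Let $x=x(o)$ be any minimum point.

For $i\geq1$, choose a ball $B(v_i,\rho_i)\in\mathcal B_i$ at which the minimum defining $f_i(x)$ is attained, and set $t_i=|xv_i|$ and $a_i=a_{p_i,\rho_i}(t_i)$. Also set $v_0=o$, $t_0=|xo|$ and $a_0=p_0$. By~\eqref{equation:concave}, for every $y\in M$ we have
\begin{equation}
\label{equation:each}
f_i(y)-f_i(x)\leq a_i\big(|yv_i|^2-t_i^2\big),
\end{equation}
and therefore
\begin{equation}
\label{equation:majorant}
0\leq F_o(y)-F_o(x)\leq\sum_{j=0}^na_j\big(|yv_j|^2-t_j^2\big).
\end{equation}

\emph{The first-order condition.} Let $J$ be the set of $j\in\{0,\dots,n\}$ with $a_jt_j>0$. For $j\in J$, fix a unit speed shortest path $\gamma_j$ from $x$ to $v_j$. Denote by $\varphi_{jk}$ the angle between $\gamma_j$ and $\gamma_k$, and put
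\[
b_k=\sum_{j\in J}a_jt_j\cos\varphi_{jk}\quad\text{for }k\in J.
\]
Let $k\in J$ and $y=\gamma_k(h)$ for a small $h>0$. Then
\begin{equation}
\label{equation:terms}
a_j\big(|yv_j|^2-t_j^2\big)\leq
\begin{cases}
p_jh^2-2ha_jt_j\cos\varphi_{jk}, & j\in J,\\
p_jh^2, & j\notin J.
\end{cases}
\end{equation}
The first line follows from~\eqref{equation:hinge}. In the second, either $a_j=0$ or $v_j=x$. Now~\eqref{equation:majorant} gives $0\leq h^2-2hb_k$ for all small $h>0$, so $b_k\leq0$. On the other hand, $\sum_{k\in J}a_kt_kb_k\geq0$ by~\eqref{equation:gram}. Thus
\begin{equation}
\label{equation:balance}
b_k=0\quad\text{for all }k\in J.
\end{equation}

\emph{Proof of} (a). Suppose that $x\in U_k\setminus U_k'$. Since $x\in U_k$, we have $f_k(x)<0$, and so $t_k<\rho_k$. Since $x\notin U_k'$, we have $t_k>(1-p_k)\rho_k$. Hence $a_kt_k=(1-p_k)(\rho_k-t_k)>0$, that is, $k\in J$. For $y=\gamma_k(h)$ with small $h>0$, the middle line of the definition of $\psi_{p_k,\rho_k}$ gives
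\[
f_k(y)-f_k(x)\leq\psi_{p_k,\rho_k}(t_k-h)-\psi_{p_k,\rho_k}(t_k)=-2ha_kt_k-(1-p_k)h^2.
\]
We estimate the other terms of $F_o$ by~\eqref{equation:each} and~\eqref{equation:terms}. Using~\eqref{equation:balance}, we get
\[
F_o(y)-F_o(x)\leq-2hb_k+\Big(\sum_{j\neq k}p_j-(1-p_k)\Big)h^2=(p_0+\dots+p_n-1)h^2<0.
\]
This contradicts the choice of $x$.

\emph{Proof of} (b). We may assume that $t_0>0$. Then the equality $b_0=0$ gives $p_0t_0\leq\sum_{i\geq1}a_it_i$. Also $a_it_i\leq p_i\rho_i\leq p_iR$, because $a_i\leq p_i$, and $a_i=0$ when $t_i\geq\rho_i$.

\emph{Proof of} (c). Let $\eta_j\in T_xM$ lead to $v_j$, so that $|\eta_j|=t_j$. By~\eqref{equation:exp} and~\eqref{equation:majorant},
\[
0\leq F_o(\exp_x\xi)-F_o(x)\leq|\xi|^2-2\Big\langle\xi,\sum_{j=0}^na_j\eta_j\Big\rangle\quad\text{for all }\xi\in T_xM.
\]
It follows that
\begin{equation}
\label{equation:mean}
\sum_{j=0}^na_j\eta_j=0
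\qquad\text{and}\qquad
F_o(y)-F_o(x)\leq|xy|^2\quad\text{for all }y\in M.
\end{equation}
Let $x'=x(o')$, and let $\eta'\in T_xM$ lead to $o'$. We apply~\eqref{equation:exp} and~\eqref{equation:each} to the function $F_{o'}$, and use $\sum_{i\geq1}a_i\eta_i=-p_0\eta_0$. This gives
\[
F_{o'}(x')-F_{o'}(x)\leq F_{o'}(\exp_x\xi)-F_{o'}(x)\leq|\xi|^2-2p_0\langle\xi,\eta'-\eta_0\rangle.
\]
Take $\xi=p_0(\eta'-\eta_0)$. Since $|oo'|\leq|\eta'-\eta_0|$ by~\eqref{equation:exp}, we obtain
\[
F_{o'}(x)-F_{o'}(x')\geq p_0^2|\eta'-\eta_0|^2\geq p_0^2|oo'|^2.
\]
The inequality in~\eqref{equation:mean}, applied to $o'$ and $x'$, shows that the left-hand side is at most $|xx'|^2$.
\end{proof}

\section{Back to planks and zones}
\label{section:zones}

\begin{proof}[Proof of Corollary~\ref{corollary:planks}]
By Theorem~\ref{theorem:main}, it suffices to check that a plank $E=u^{-1}([a,b])$ satisfies $w(E)\leq(b-a)/L$. Let $(b-a)/L<p<1$. Given $y\in M$, choose $v\in u^{-1}(0)$ and $v'\in u^{-1}(L)$ with $|yv|+|yv'|=L$. Since $u$ is $1$-Lipschitz,
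\[
\dist(v,E)+\dist(v',E)\geq a+(L-b)>(1-p)\big(|yv|+|yv'|\big).
\]
So one of the points $v,v'$ satisfies~\eqref{equation:width}.
\end{proof}

In fact $w(E)=(b-a)/L$, as one sees by applying Theorem~\ref{theorem:main} to $E$ and the two planks $u^{-1}([0,a])$ and $u^{-1}([b,L])$.

\begin{proof}[Proof of Corollary~\ref{corollary:kadets}]
Fix $i$ and $y\in S$. For small $\varepsilon>0$, the point $\varepsilon y\in C_i$ is within distance $\sin\alpha_i$ of the boundary of $C_i$. Hence some unit vector $v_\varepsilon$ satisfies
\[
\sin\alpha_i\leq\sup_{z\in C_i}\langle z,v_\varepsilon\rangle\leq\sin\alpha_i+\varepsilon\langle y,v_\varepsilon\rangle.
\]
Passing to a limit point as $\varepsilon\to0$, we find $v\in S$ with $\langle y,v\rangle\geq0$ and $\langle z,v\rangle\leq\sin\alpha_i$ for all $z\in C_i$. In the spherical metric this means that $|yv|\leq\pi/2$ and $\dist(v,C_i\cap S)\geq\pi/2-\alpha_i$. Thus $w(C_i\cap S)\leq2\alpha_i/\pi$. The zone between the two caps has relative width $1-2\alpha/\pi$. Together with the sets $C_i\cap S$ it covers $S$, and Theorem~\ref{theorem:main} applies.
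\end{proof}

For Theorem~\ref{theorem:partial} we use the same functions $F_o$, but we replace the Lipschitz bound by a bound for the Jacobian. The expressions $t/\sin t$ and $t\cot t$ are equal to $1$ at $t=0$.

\begin{proof}[Proof of Theorem~\ref{theorem:partial}]
Write $Z_i=\{y\in S:|\langle y,e_i\rangle|\leq\sin\alpha_i\}$, where $e_i\in S$ and $\sum\alpha_i=\alpha$. Choose $p_i>2\alpha_i/\pi$ and $p_0>0$ so that $P+p_0<1$, where $P=p_1+\dots+p_n$. Put
\[
\beta=\frac{\pi P}{2(P+p_0)}<\frac\pi2.
\]
Choose $\rho_i>\pi/2$ with $(1-p_i)\rho_i<\pi/2-\alpha_i$, and let $\mathcal B_i$ consist of the two balls $B(\pm e_i,\rho_i)$. Then $U_i=S$, and $U_i'$ is disjoint from $Z_i$. Let $G$ be the set of all minimum points of all the functions $F_o$, $o\in S$. It is compact, and by the proof of Theorem~\ref{theorem:balls} it misses every zone.

Fix $o$ and a minimum point $x$ of $F_o$, and keep the notation of that proof. For $i\geq1$, the point $v_i$ is the nearer of $\pm e_i$ to $x$. Hence $t_i\leq(1-p_i)\rho_i<\pi/2$ and $a_i=p_i$. By~\eqref{equation:mean},
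\begin{equation}
\label{equation:spheremean}
\sum_{j=0}^np_j\eta_j=0.
\end{equation}

First, we show that $t_0\leq\beta$. Write $\eta_0=t_0\xi$ with $|\xi|=1$, and put $h=2\beta$ and $y=\exp_x(h\xi)$. Then $-y=\exp_x(-(\pi-h)\xi)$. By~\eqref{equation:exp},
\[
\dist(y,-v_i)=\dist(-y,v_i)\leq|(\pi-h)\xi+\eta_i|,\qquad |yo|\leq|h-t_0|.
\]
We bound $f_i(y)$ using the ball $B(-v_i,\rho_i)$ and~\eqref{equation:concave}. Together with~\eqref{equation:spheremean}, this gives
\begin{align*}
0\leq F_o(y)-F_o(x)&\leq P(\pi-h)^2-2(\pi-h)p_0t_0+p_0(h^2-2ht_0)\\
&=P(\pi-h)^2+p_0h^2-2\pi p_0t_0=2\pi p_0(\beta-t_0).
\end{align*}

Next, we recover $o$ from $x$ by a smooth map. Outside the great spheres $e_i^\perp\cap S$, the function $\Phi(z)=\frac12\sum_{i\geq1}p_i\dist(z,\{\pm e_i\})^2$ is smooth. So is the map
\[
T(z)=\exp_z\big(\nabla\Phi(z)/p_0\big).
\]
By~\eqref{equation:spheremean}, we have $\nabla\Phi(x)=p_0\eta_0$, and so $T(x)=o$. In particular, $T(G)=S$. Let $H$ be the Hessian at $x$ of the function $z\mapsto\frac12\sum_{j=0}^np_j|zv_j|^2$. It is positive semidefinite by~\eqref{equation:majorant}. Differentiating the identity $\nabla\Phi(z)=p_0\exp_z^{-1}T(z)$ at $z=x$, we get $H=p_0\,(D\exp_x^{-1})_o\circ DT_x$. Therefore
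\[
|\det DT_x|=q^{d-1}\det(H/p_0),\quad\text{where } q=\frac{\sin t_0}{t_0}\in\Big[\frac2\pi,1\Big].
\]

At distance $t$ from $v$, the Hessian of $\frac12\dist(\cdot,v)^2$ has the eigenvalue $1$ once and the eigenvalue $t\cot t$ with multiplicity $d-1$. Thus
\[
\tr H\leq1+d\kappa,\quad\text{where }\kappa=\sum_{j=0}^np_jt_j\cot t_j>0.
\]
To estimate $\kappa$, note that $\frac{t_j}{\sin t_j}v_j=(t_j\cot t_j)\,x+\eta_j$ in $\R^{d+1}$. Hence~\eqref{equation:spheremean} can be written as
\[
\kappa x=\sum_{j=0}^np_j\frac{t_j}{\sin t_j}\,v_j.
\]
We take the inner product with $o=v_0$ and use $t_0\leq\beta$ and $t_i<\pi/2$. This yields
\[
\kappa\cos\beta\leq\frac{p_0}{q}+\frac\pi2\,m(o),\quad\text{where } m(o)=\sum_{i=1}^np_i|\langle e_i,o\rangle|.
\]
By the inequality of arithmetic and geometric means,
\[
|\det DT_x|\leq\frac1q\Big(\frac{q\tr H}{d\,p_0}\Big)^d
\leq\frac{\pi}{2\cos^d\beta}\Big(1+\frac1{d\,p_0}+\frac{\pi\, m(o)}{2p_0}\Big)^d\leq\Lambda(o),
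\]
where
\[
\Lambda(o)=\frac{\pi}{2\cos^d\beta}\exp\Big(\frac{1+\frac\pi2\,d\cdot m(o)}{p_0}\Big).
\]

Finally, the mean of $m$ over $S$ is at most $P/\sqrt d$, because the mean of $\langle e_i,o\rangle^2$ is $1/(d+1)$. Since $T(G)=S$, the area formula and Jensen's inequality give
\[
\sigma(G)\geq\int_G\frac{|\det DT_x|}{\Lambda(T(x))}\,\mathrm d\sigma(x)\geq\int_S\frac{\mathrm d\sigma(o)}{\Lambda(o)}
\geq\frac2\pi\exp\Big(-\frac{1+\frac\pi2P\sqrt d}{p_0}\Big)\cos^d\beta.
\]
Let $p_i\to2\alpha_i/\pi$ and $p_0\to1-2\alpha/\pi$. Then $\frac\pi2P\to\alpha$ and $\beta\to\alpha$, and the theorem follows.
\end{proof}

\section{Discussion}
\label{section:discussion}

We begin with two remarks on the sharpness of Theorem~\ref{theorem:main}.

\begin{remark*}
Let $M$ be a closed $d$-dimensional Riemannian manifold, and let $0<w<1$ and $\varepsilon>0$. By Vitali's covering theorem and compactness, $M$ can be covered by finitely many arbitrarily small open balls of total volume at most $(1+\varepsilon)\vol M$. Shrink them by the factor $1-w$, and let $E$ be the complement of their union. Then $w(E)\leq w$ and $\vol(M\setminus E)\leq(1+2\varepsilon)(1-w)^d\vol M$. So the factor in part (ii) cannot be improved on any $M$.
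\end{remark*}

\begin{remark*}
Part (i) needs some hypothesis on the geometry. Consider the polyhedron
\[
X=\{z\in[0,1]^3: z_1+z_2+z_3+\min(z_1,z_2,z_3)\leq1\}
\]
with the length metric induced by the maximum norm. Starting at $z\in X$, increase $z_i$ at unit speed, and decrease each of the other coordinates at unit speed until it vanishes. This path stays in $X$ and reaches the $i$th basis vector at time $1-z_i$, which is therefore the distance from $z$ to that vector. Taking this vector as $v$ in~\eqref{equation:width}, we see that $\{z\in X:z_i\leq1/4\}$ has relative width at most $1/4$. These three sets cover $X$.
\end{remark*}

For $n=1$, part (ii) is close to the Bishop--Gromov inequality, which requires only nonnegative Ricci curvature. We do not know whether Theorem~\ref{theorem:main} holds under that weaker assumption.

Bezdek and Schneider~\cite{BS} proved that convex spherical domains covering a cap of radius $\alpha\geq\pi/2$ have inradii adding up to at least $\alpha$. The same is conjectured for $\alpha<\pi/2$; see~\cite{Pol}. We do not settle this conjecture. Corollary~\ref{corollary:kadets} gives the analogous inequality for every $\alpha\leq\pi/2$, but it requires the antipodal cap to be covered as well.

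We also have not removed the subexponential factor from Theorem~\ref{theorem:partial}. The exact statement would be the spherical counterpart of~\cite{BP}. By~\cite{Pol}, it holds when only two components are left uncovered.

\begin{conjecture}
Among all finite collections of zones on $S$ with a given total width, a single zone covers the largest measure.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Ambrus} G.~Ambrus, \emph{A generalization of Bang's lemma}, Proc. Amer. Math. Soc. \textbf{151} (2023), 1277--1284.

\bibitem{BP} E.~Bakaev and A.~Polyanskii, \emph{Optimal partial plank coverings}, arXiv:2607.27483 (2026).

\bibitem{Balitskiy} A.~Balitskiy, \emph{A multi-plank generalization of the Bang and Kadets inequalities}, Israel J. Math. \textbf{245} (2021), 209--230.

\bibitem{Bang} T.~Bang, \emph{A solution of the ``plank problem''}, Proc. Amer. Math. Soc. \textbf{2} (1951), 990--993.

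\bibitem{Bezdek} K.~Bezdek, \emph{Tarski's plank problem revisited}, Bolyai Soc. Math. Stud. \textbf{24} (2013), 45--64.

\bibitem{BS} K.~Bezdek and R.~Schneider, \emph{Covering large balls with convex sets in spherical space}, Beitr\"age Algebra Geom. \textbf{51} (2010), 229--235.

\bibitem{BBI} D.~Burago, Yu.~Burago, and S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem{Cabre} X.~Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997), 623--665.

\bibitem{CE} J.~Cheeger and D.~G.~Ebin, \emph{Comparison theorems in Riemannian geometry}, North-Holland, 1975.

\bibitem{CMS} D.~Cordero-Erausquin, R.~J.~McCann, and M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001), 219--257.

\bibitem{FT} L.~Fejes T\'oth, \emph{Exploring a planet}, Amer. Math. Monthly \textbf{80} (1973), 1043--1044.

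\bibitem{GKP} A.~Glazyrin, R.~Karasev, and A.~Polyanskii, \emph{Covering by planks and avoiding zeros of polynomials}, arXiv:2112.05382 (2021).

\bibitem{GKP2} A.~Glazyrin, R.~Karasev, and A.~Polyanskii, \emph{Extensions of polynomial plank covering theorems}, arXiv:2211.10886 (2022).

\bibitem{HH} T.~Hotz and S.~Huckemann, \emph{Intrinsic means on the circle: uniqueness, locus and asymptotics}, Ann. Inst. Statist. Math. \textbf{67} (2015), 177--193.

\bibitem{JP} Z.~Jiang and A.~Polyanskii, \emph{Proof of L\'aszl\'o Fejes T\'oth's zone conjecture}, Geom. Funct. Anal. \textbf{27} (2017), 1367--1377.

\bibitem{Kadets} V.~Kadets, \emph{Coverings by convex bodies and inscribed balls}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1491--1495.

\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. \textbf{7} (1997), 535--560.

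\bibitem{LB} H.~Le and D.~Barden, \emph{On the measure of the cut locus of a Fr\'echet mean}, Bull. London Math. Soc. \textbf{46} (2014), 698--708.

\bibitem{Munzner} H.~F.~M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren}, Math. Ann. \textbf{251} (1980), 57--71.

\bibitem{OM} O.~Ortega-Moreno, \emph{An optimal plank theorem}, Proc. Amer. Math. Soc. \textbf{149} (2021), 1225--1237.

\bibitem{Pol} A.~Polyanskii, \emph{A cap covering theorem}, arXiv:2006.02192 (2020).

\bibitem{Zhao} Y.~Zhao, \emph{Exploring a planet, revisited}, arXiv:2110.04376 (2021).

\end{thebibliography}

\end{document}
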